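\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\sg}{\mathsf g}
\newcommand{\sa}{\mathsf a}
\newcommand{\bb}{\mathsf b}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
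\newcommand{\Var}{\operatorname{Var}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ks}{{k_\star}}
\newcommand{\Op}{O_\prec}

\title{Strong Gaussian Equivalence and Spectral Phase Transitions\\ for Non-Linear Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random matrices that can be built from independent Gaussian matrices of proportional sizes by finitely many sums, products, transpositions and smooth entry-wise non-linearities. There is no restriction on the depth or on the reuse of a matrix. We prove that each non-linear step is the sum of an explicit polynomial in the earlier matrices and of a remainder. Once its rows and columns are centered, this remainder can be replaced by a Gaussian matrix without changing the limiting operator norm of any polynomial. For odd non-linearities no centering is needed. This extends the strong convergence theorem of Haagerup and Thorbj{\o}rnsen to entry-wise operations, and it establishes the Gaussian equivalence principle at the level of spectral edges and outliers. As an application, we determine the BBP transition of the non-linear spiked model when the entries of the noise are dependent.
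\end{abstract}

\tableofcontents

\section{Introduction and Notations}

\subsection{Introduction}

A rank-one perturbation of a large random matrix creates an isolated eigenvalue only when its strength exceeds a threshold. This is the BBP transition \cite{BBP,BGN}. Guionnet, Ko, Krzakala, Mergny and Zdeborov\'a \cite{GKKMZ} showed that it survives an entry-wise non-linearity. They considered
\begin{equation}\label{eq:Y}
Y_{ij}=\frac1{\sqrt N}\Big[f\Big(Z_{ij}+\frac{\gamma}{\sqrt N}x_ix_j\Big)-\vartheta_0\Big],
\end{equation}
where $\vartheta_k=\E f^{(k)}(Z_{12})$. Let $\ks$ be the first $k\ge1$ with $\vartheta_k\neq0$. For $\gamma$ of order $N^{(1-1/\ks)/2}$, they proved that $Y$ is close in norm to a Wigner matrix with a spike along the vector $x^{\ks}=(x_i^{\ks})_i$. Related work treats rectangular matrices \cite{Fel}, optimal estimation \cite{MKKZ} and fluctuations \cite{LL,CL}. In all of it the $Z_{ij}$ are independent, so the spectrum of $f(Z)$ is classical.

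The applications behind \eqref{eq:Y} are kernel methods and neural networks, and there the noise is not independent. It is a product of matrices, which may themselves be outputs of earlier non-linearities. The working rule in this setting is the \emph{Gaussian equivalence principle}: a non-linearity acts as a linear map followed by the addition of fresh Gaussian noise. For the empirical spectral measure, it has been studied for kernel matrices \cite{CS}, random features \cite{PW}, deep networks at initialization \cite{FW} and orthogonally invariant matrices \cite{SW}. Traffic probability offers a general language for such limits \cite{Male,DM,GJKP}.

A phase transition concerns a single eigenvalue, which the spectral measure does not see. Results on extreme eigenvalues have been obtained one model at a time. The closest to ours are those of Fan and Montanari \cite{FM} and of Kogan, Nandy and Huang \cite{KNH} on kernel matrices, of Benigni and P\'ech\'e \cite{BP} on one-layer networks, and of Wang, Wu and Fan \cite{WWF} on deep networks with independent layers. The spikes created by one large gradient step are described in \cite{MLHD}. For polynomial non-linearities, the theory of graph matrices bounds operator norms in great generality up to logarithmic or constant factors \cite{AMP,BLNH}, with sharper bounds for particular families in \cite{HKPX} and later work.

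When there is no entry-wise operation, one theorem answers all such questions. By Haagerup and Thorbj{\o}rnsen \cite{HT}, and Schultz \cite{Sch} in the real case, the norm of every polynomial in independent Gaussian matrices converges to the value given by free probability. The aim of this paper is to prove the analogous theorem when entry-wise non-linearities are allowed in any number and any order. To our knowledge, no result of this generality was available.

\subsection{Motivating Examples}\label{sec:ex}

\paragraph{Kernel PCA.} Take $N$ data points $(g_i,\sqrt\gamma\,x_i)\in\R^{d+1}$, where the $g_i$ are standard Gaussian vectors and $d$ is proportional to $N$. Their kernel matrix has the form \eqref{eq:Y} with $Z_{ij}=\langle g_i,g_j\rangle/\sqrt N$. The noise is now a Wishart matrix, and one would like to know how its correlations move the threshold.

\paragraph{Training a deep network.} Let $F_0$ be a data matrix and $W_1,\dots,W_{n+1}$ be weight matrices. Let $T$ be a matrix of targets, with all dimensions proportional to $N$. One step of gradient descent on $\frac12\|W_{n+1}F_n-T\|_F^2$ reads
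\begin{equation}\label{eq:GD}
\begin{gathered}
F_l=N^{-1/2}f(\sqrt N\,W_lF_{l-1}),\qquad B_{n+1}=W_{n+1}F_n-T,\\
B_l=f'(\sqrt N\,W_lF_{l-1})\odot(W_{l+1}^\top B_{l+1}),\qquad W_l\leftarrow W_l-\delta\,B_lF_{l-1}^\top .
\end{gathered}
\end{equation}
After this step the weights depend on the data and on each other. Arguments that condition on the previous layers to obtain independent rows no longer apply.

\subsection{Summary of the Main Results}

We call a \emph{program} any finite sequence of operations of the above kind applied to Gaussian matrices. Let $\Pi$ be the projection that subtracts from a vector its mean.

\begin{theo}[Strong Gaussian Equivalence (Informal)]
Each non-linear step $X_t$ of a program splits as $X_t=\Lambda_t+S_t$, where $\Lambda_t$ is an explicit polynomial in the earlier matrices. Every polynomial in the Gaussian inputs and the matrices $\Pi S_t\Pi$ has the same limiting norm as if the $S_t$ were Gaussian matrices independent of the inputs, with an explicit covariance. If all the non-linearities are odd, $\Pi$ can be omitted.
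\end{theo}

Some centering is necessary, because row sums are known to create outliers for non-odd functions \cite{BP,KNH}. The theorem says that they are the only obstruction, at any depth.

\begin{cor}[The BBP Transition with Dependent Noise (Informal)]
Let $Z/\sqrt N$ be any symmetric polynomial in Gaussian matrices. The matrix $\Pi Y\Pi$ has a BBP transition at the scale $\gamma\asymp N^{(1-1/\ks)/2}$, governed by an explicit free convolution. If $\ks\ge2$, the non-linearity erases the correlations of the noise: the transition is the same as for independent Gaussian noise of the same variance.
\end{cor}

\paragraph{Organization of the paper -} Section~\ref{sec:main} defines programs and their Gaussian equivalents and states the results. Section~\ref{sec:var} gives variants and lists what is not covered. Section~\ref{sec:outline} outlines the proof, which occupies Sections~\ref{sec:words} to~\ref{sec:out}. Section~\ref{sec:spike} treats the spiked model.

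\subsection{Notations}

Fix $\rho_1,\dots,\rho_r>0$. All matrices are indexed by $I=I_1\sqcup\dots\sqcup I_r$, where $|I_a|=N_a=\lfloor\rho_aN\rfloor$. A rectangular matrix is a matrix supported on one \textbf{block} $I_a\times I_b$. The case $r=1$ contains all the ideas.

Let $p_a$ be the coordinate projection on $I_a$, and let $u_a$ be the unit vector that is constant and positive on $I_a$. We write $\mathrm{Id}$ for the identity matrix and set
\[
J_{ab}=u_au_b^\top,\qquad \Pi=\mathrm{Id}-\sum_aJ_{aa},\qquad \cD=\operatorname{span}(p_a),\qquad \sE(A)=\sum_a\frac{\Tr(p_aA)}{N_a}\,p_a .
\]
The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. For deterministic $\delta$, we write $A\prec\delta$ or $A=\Op(\delta)$ if $(\E\|A\|^q)^{1/q}\le C_{q,\varepsilon}N^\varepsilon\delta$ for all $q\ge1$ and $\varepsilon>0$. These bounds are uniform in auxiliary indices and parameters. They are stable under products and under maxima over polynomially many terms. A function is \textbf{smooth} if it is $C^\infty$ and each of its derivatives has polynomial growth. The matrices $G_1,G_2,\dots$ are independent and have independent $\mathcal N(0,1/N)$ entries.

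\section{Main Results}\label{sec:main}

\subsection{Model and Assumptions}

A \textbf{program} is a list $X_1,\dots,X_m$ that does not change with $N$, in which each $X_t$ is attached to a block $I_a\times I_b$. It satisfies the following assumptions.
\begin{enumerate}[leftmargin=1.3cm,label={(\bfseries H\arabic*)}]
\item The first matrices are the \textbf{inputs} $X_t=p_aG_tp_b$.
\item Each later matrix is a \textbf{non-linear step}:
\[
(X_t)_{ij}=\frac1{\sqrt N}\Big[f_t\big(\sqrt N(P_{t,1})_{ij},\dots,\sqrt N(P_{t,d})_{ij}\big)-m_t\Big]\qquad\text{for }(i,j)\in I_a\times I_b,\ i\ne j,
\]
and all its other entries vanish. Here $f_t$ is smooth, and $P_{t,l}=p_aP_{t,l}p_b$ is a non-commutative polynomial in the matrices $p_c$, $J_{cc'}$, $X_u$ and $X_u^\top$ with $u<t$.
\end{enumerate}
The constant $m_t$ is the limiting mean of $f_t$, computed in \eqref{eq:step} below. Hadamard products are the case $f_t(y,z)=yz$.

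The program is \textbf{odd} if $f_t(-z)=-f_t(z)$ for all $t$ and no $P_{t,l}$ contains a letter $J$. A polynomial is \textbf{centered} if non-linear steps enter it only through $\Pi X_u\Pi$ and its transpose. The program is centered if all the $P_{t,l}$ are.

\subsection{Reminder on Gaussian Families}\label{sec:reminder}

A \textbf{Gaussian family} is a list $\tilde S=(\tilde S_t)$ of fixed linear combinations of the matrices $p_aG_kp_b$ and their transposes, each supported on one block. Let $U$ and $V$ range over the $\tilde S_t$ and their transposes. The covariance of the family is $\kappa(U,V)=N\,\E[U_{ij}V_{ij}]$, where $(i,j)$ is an off-diagonal position in their common block. We set $\kappa(U,V)=0$ if their blocks differ.

The limit of $\tilde S$ is a $\cD$-valued semicircular family $s$, see \cite[Chapters 9 and 10]{MS}. It lives in a $C^*$-algebra with a faithful trace $\tau$, normalized by $\tau(p_a)=\rho_a$, and a conditional expectation $\sE$ onto $\cD$. Transposes become adjoints. If $y,y'$ are elements of the family or their adjoints and $y$ is on the block $(a,b)$, then $\sE(y)=0$ and $\sE(y\,p_b\,y'^*)=\rho_b\,\kappa(y,y')\,p_a$. All other moments follow from
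\begin{equation}\label{eq:rec}
\sE(y\,y_1\cdots y_n)=\sum_k\sE\big(y\,\sE(y_1\cdots y_{k-1})\,y_k\big)\,\sE(y_{k+1}\cdots y_n),
\end{equation}
where the letters $y_k$ may also be projections $p_a$, and the sum runs over those that are not.

A \textbf{pencil} is an element $l=\sa_0+\hat l$ with $\hat l=\sum_t(\sa_t\otimes s_t+\sa_t^*\otimes s_t^*)$. Here $\sa_t\in M_k(\mathbb C)$, and $\sa_0$ is a self-adjoint element of $\cB=M_k(\mathbb C)\otimes\cD$. For $\bb,\zeta\in\cB$, set $\eta(\bb)=\sE(\hat l\,\bb\,\hat l)$ and $\sg(\zeta)=\sE((\zeta-l)^{-1})$. We use two published facts.
\begin{enumerate}[leftmargin=1.3cm,label={(\bfseries F\arabic*)}]
\item\label{F1} If $\operatorname{Im}\zeta>0$, then $\sg(\zeta)$ is the unique solution with negative imaginary part of $(\zeta-\sa_0-\eta(\sg))\,\sg=1$ \cite{HRS}. By analytic continuation, the equation also holds for $\zeta$ near any real $x\notin\spec(l)$.
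\item\label{F2} Let $\hat S$ be a family of random matrices, and let $L$ be the pencil $l$ evaluated at $\hat S$. Suppose that for every pencil and every $\varepsilon>0$, almost surely $\spec(L)\subset\spec(l)+(-\varepsilon,\varepsilon)$ for large $N$. Then almost surely $\limsup\|Q(\hat S)\|\le\|Q(s)\|$ for every polynomial $Q$ in the $p_a$, the $\hat S_t$ and their transposes. This is the linearization trick \cite[Theorem 2.2 and Section 7]{HT}.
\end{enumerate}

\subsection{The Gaussian Equivalent of a Program}\label{sec:equiv}

We construct \textbf{generators} $S_1,\dots,S_m$ and a covariance $\kappa$ recursively. For the inputs, $S_t=X_t$ and $\kappa$ is their true covariance. Suppose that the construction is done before step $t$, and let $s$ be the semicircular family with covariance $\kappa$.

From now on a polynomial is a formal polynomial in the letters $p_a,J_{ab},S_u,S_u^\top$. It is evaluated at $s$ by setting $J_{ab}=0$, and $\sE(Q)$ stands for $\sE(Q(s))$. For a monomial $Q=y_1\cdots y_n$, define
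\begin{equation}\label{eq:lw}
\ell(Q)=\sum_k\sE(y_1\cdots y_{k-1})\,y_k\,\sE(y_{k+1}\cdots y_n),\qquad w(Q)=Q-\sE(Q)-\ell(Q),
\end{equation}
where the sum runs over the letters that are generators or transposed generators. Extend $\ell$ and $w$ by linearity. Thus $\ell(Q)$ is a linear combination of generators and their transposes.

Let $\cG$ be the span of the polynomials $w(Q)$, the inputs and the transposed inputs. Let $\xi$ be the centered Gaussian process on $\cG$ with
\[
\E\,\xi(W)\xi(W')=\sum_{a,b}\frac{\tau\big(p_aW(s)\,p_bW'(s)^*\big)}{\rho_a\rho_b}.
\]
The variable $\xi(W)$ will be the limit of an entry of $\sqrt NW$. For earlier non-linear steps, $\xi(S_u)$ and $\xi(S_u^\top)$ are already defined as smooth functions of this process. We can therefore set $\xi(Q)=\xi(w(Q))+\xi(\ell(Q))$ for every polynomial.

Rewrite the $P_{t,l}$ as polynomials in the earlier generators. Substituting the definitions gives
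\[
f_t\big(\xi(P_{t,1}),\dots,\xi(P_{t,d})\big)=\varphi_t\big(\xi(W_1),\dots,\xi(W_n)\big)
\]
for a smooth function $\varphi_t$ and some $W_k\in p_a\cG p_b$. Each $W_k$ is an input, a polynomial $w(P_{u,l})$ with $u\le t$, or a transpose of one of these. With expectations taken at $(\xi(W_k))_k$, define
\begin{equation}\label{eq:step}
m_t=\E\varphi_t,\qquad \Lambda_t=\sum_k\E[\partial_k\varphi_t]\,W_k,\qquad S_t=X_t-\Lambda_t .
\end{equation}
Let $\psi_t(z)=\varphi_t(z)-m_t-\sum_k\E[\partial_k\varphi_t]z_k$. We set $\xi(S_t)=\psi_t((\xi(W_k))_k)$ and $\xi(S_t^\top)=\psi_t((\xi(W_k^\top))_k)$. Finally, we extend the covariance by $\kappa(U,V)=\E\,\xi(U)\xi(V)$ for generators or transposed generators on the same block.

This covariance is unchanged when $U$ and $V$ are both transposed, so it is the covariance of a Gaussian family. By Gaussian integration by parts, $\kappa$ vanishes between an input and a non-linear generator. At finite $N$, the construction gives the exact identity
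\begin{equation}\label{eq:exact}
\sqrt N(S_t)_{ij}=\psi_t\big(\sqrt N(W_1)_{ij},\dots,\sqrt N(W_n)_{ij}\big),\qquad (i,j)\in I_a\times I_b,\ i\ne j .
\end{equation}

\begin{rem}
If no $\ell(P_{t,l})$ involves a non-linear generator, the arguments of $f_t$ are asymptotically Gaussian. We then recover the familiar rule $\Lambda_t=\sum_l\E[\partial_lf_t]\,(P_{t,l}-\sE(P_{t,l}))$. In general the arguments are not Gaussian, and the generators of different steps are correlated.
\end{rem}

\subsection{Strong Gaussian Equivalence}

Let $\tilde S$ be a Gaussian family with covariance $\kappa$, independent of the program. For inputs, put $\hat S_t=S_t$. For non-linear steps, put
\begin{equation}\label{eq:hat}
\hat S_t=\begin{cases}S_t&\text{if the program is odd},\\ \Pi S_t\Pi+\tilde S_t-\Pi\tilde S_t\Pi&\text{otherwise}.\end{cases}
\end{equation}
In words, we keep $S_t$ and resample only its row and column sums. In both cases $\Pi\hat S_t\Pi=\Pi S_t\Pi$.

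\begin{theo}[Strong Gaussian Equivalence]\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}, and let $Q$ be a polynomial.
\begin{enumerate}[(i)]
\item Almost surely, $\|Q(\hat S)\|$ and $\|Q(\tilde S)\|$ converge to the same deterministic limit. If $Q$ contains no letter $J$, this limit is $\|Q(s)\|$.
\item If $Q$ contains no letter $J$, then $v^\top\big(Q(\hat S)-\sE(Q)\big)v'\prec N^{-1/2}$, uniformly over deterministic unit vectors $v,v'$.
\item We have $\sE(Q(S))=\sE(Q)+\Op(N^{-1/2})$, and the same holds for $\hat S$.
\end{enumerate}
\end{theo}

The \textbf{Gaussian equivalent} of the program consists of the matrices $\tilde X_t=\Lambda_t(\tilde S)+\tilde S_t$, with $\Lambda_t=0$ for inputs.

\begin{cor}[Equivalence of the Spectra]\label{cor:prog}
Let $Q$ be a polynomial in $p_a,J_{ab},X_t,X_t^\top$. Assume either that the program is odd, or that the program and $Q$ are both centered. Then $\|Q(X)\|$ and $\|Q(\tilde X)\|$ have the same almost sure limit. If $Q$ is symmetric, the spectra of these two matrices, outliers included, have the same limit in Hausdorff distance. If moreover the program is odd and $Q$ contains no letter $J$, there is no outlier.
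\end{cor}

\subsection{Phase Transition for the Spiked Model with Dependent Noise}

Let $\rho_1=1$, and let $P=p_1Pp_1$ be a symmetric polynomial in the matrices of a program. Set $Z=\sqrt NP$. Let $f$ be smooth, put $\vartheta_k=\E f^{(k)}(\xi(P))$, and assume that $\ks=\min\{k\ge1:\vartheta_k\ne0\}$ is finite. The $x_i$ are i.i.d., independent of the program, and have moments of all orders. Define the $N\times N$ matrix $Y$ by \eqref{eq:Y} off the diagonal and by zero on it, with
\[
\gamma=\gamma_0N^{\frac12(1-1/\ks)} .
\]
Let $Y^0$ be the same matrix with $\gamma=0$. It is a non-linear step, so Theorem~\ref{thm:main} applies to it.

\begin{prop}[Rank-One Equivalence]\label{prop:rank1}
We have
\[
Y=Y^0+\gamma_0^{\ks}\,\frac{\vartheta_\ks}{\ks!}\,\frac{x^{\ks}(x^{\ks})^\top}{N}+\Op\big(N^{-1/(2\ks)}\big).
\]
\end{prop}

Suppose now that $P$ is a polynomial in the inputs and their transposes. Then $\xi(P)$ is Gaussian. Put $\sigma^2=\Var f(\xi(P))-\vartheta_1^2\Var\xi(P)$. Let $\nu$ be the free additive convolution of the limiting spectral law of $\vartheta_1(P-\sE(P))$ with the semicircle law of variance $\sigma^2$. Let $b$ be the right edge of $\nu$, and let $G_\nu(z)=\int(z-y)^{-1}\nu(\dd y)$.

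\begin{cor}[The BBP Transition]\label{cor:BBP}
Assume that $b>0$ and that $\theta:=\gamma_0^{\ks}\vartheta_\ks\Var(x_1^{\ks})/\ks!$ is positive. Let $\lambda_1$ be the largest eigenvalue of $\Pi Y\Pi$, with unit eigenvector $v_1$. If $\theta\,G_\nu(b^+)\le1$, then $\lambda_1\to b$ almost surely. Otherwise, almost surely,
\[
\lambda_1\to\lambda_*:=G_\nu^{-1}(1/\theta),\qquad \Big\langle v_1,\frac{\Pi x^{\ks}}{\|\Pi x^{\ks}\|}\Big\rangle^2\to\frac{-1}{\theta^2G_\nu'(\lambda_*)} .
\]
If $f$ is odd, the same holds for $Y$ itself, with $\Pi$ removed and $\Var(x_1^{\ks})$ replaced by $\E x_1^{2\ks}$.
\end{cor}

When $\ks\ge2$ we have $\vartheta_1=0$, so $\nu$ is semicircular whatever the spectrum of the noise. The threshold is then $\theta=\sigma$, and above it the two limits are $\theta+\sigma^2/\theta$ and $1-\sigma^2/\theta^2$. These are the formulas found in \cite{GKKMZ} for independent noise. The case $\theta<0$ follows by changing $f$ into $-f$.

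\section{Variants and Generalizations}\label{sec:var}

\subsection{Programs Without Centering}

For an arbitrary program, $S_t-\hat S_t$ has bounded rank. Theorem~\ref{thm:main} and eigenvalue interlacing then give the following statement.

\begin{cor}[Boundedly Many Outliers]
For every program and every symmetric polynomial $Q$, the spectral measure of $Q(S)$ converges almost surely to that of $Q(s)$. There is a constant $R$ such that, almost surely, every closed interval disjoint from $\spec(Q(s))$ contains at most $R$ eigenvalues of $Q(S)$ for large $N$.
\end{cor}

\subsection{Trained Networks and Inner Spikes}

In \eqref{eq:GD}, give the samples and each layer their own index sets, so that no diagonal is involved. The matrix $B_l$ is a non-linear step with the function $(y,z)\mapsto f'(y)z$, which is odd whenever $f$ is. Take $f$ smooth and odd, for instance $f=\tanh$. Let the data and the initial weights be Gaussian, and let the targets be given by any odd program, such as a teacher network. Then any fixed number of gradient steps, at any depth, is an odd program. By Corollary~\ref{cor:prog}, the singular values of all weight, feature and gradient matrices have the limits given by the Gaussian equivalent, and there is no outlier.

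A spike of order one with Gaussian directions is the polynomial $X_1J_{ab}X_2^\top$ in two inputs. It can be inserted at any depth of a centered program. Corollary~\ref{cor:prog} shows that it produces the same outliers as in the Gaussian equivalent.

\subsection{Scope}

We assume Gaussian inputs, smooth non-linearities and proportional dimensions. Several of the model-specific results cited in the introduction go further in one of these directions, so they are not all special cases of ours. For programs that are neither odd nor centered, we bound the number of outliers but do not locate them.

\section{Outline of the Proof}\label{sec:outline}

We show that $\hat S$ satisfies the Schwinger--Dyson equation of a Gaussian family, with an error that is small \emph{in operator norm}.

By the chain rule, the differential of a program is a sum of products of two kinds of operators acting on matrices. These are the maps $H\mapsto AHB^\top$ and the entry-wise multiplications $H\mapsto\Phi\odot H$. Section~\ref{sec:words} shows that the two kinds are asymptotically free in a strong sense, although $A$, $B$ and $\Phi$ are functions of the same Gaussian matrices. The statement is in the spirit of freeness over the diagonal \cite{ACDGM}, but its proof uses only concentration and permutation symmetry.

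Section~\ref{sec:prog} deduces the Schwinger--Dyson equation and the limiting law of the entries, by a joint induction along the program. For the entries we use a Stein kernel, as in \cite{Cha}.

Section~\ref{sec:out} excludes outliers. The argument of \cite{HT} needs an error $o(1/N)$, while ours is $N^{-1/2}$. However, for a test function supported away from the limiting spectrum, our error is multiplied by the proportion of outliers. This gives an inequality that improves itself.

We use three standard tools. Let $G$ be the tuple of all Gaussian matrices involved. Let $G'$ and $H$ be independent copies of it, and put $G^\omega=\omega G+\sqrt{1-\omega^2}\,G'$. The functions $F,F'$ below are $C^1$, and they and their differentials have moments of all orders.
\begin{enumerate}[leftmargin=1.3cm,label={(\bfseries T\arabic*)}]
\item\label{T1} \emph{Pisier's inequality} \cite{Pis}. If $F$ takes values in a normed space, then $\|F-\E F\|_{L^q}\le\frac\pi2\|DF(G)[H]\|_{L^q}$.
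\item\label{T2} \emph{The non-commutative Khintchine inequality}, see \cite{Tro}. A centered Gaussian matrix $\Gamma$ with dimensions polynomial in $N$ satisfies $(\E\|\Gamma\|^q)^{1/q}\le C\sqrt{q+\log N}\,\sigma(\Gamma)$, where $\sigma(\Gamma)^2=\max(\|\E\Gamma\Gamma^\top\|,\|\E\Gamma^\top\Gamma\|)$.
\item\label{T3} \emph{The covariance formula}, see \cite{Cha}:
\[
\E[FF']-\E[F]\,\E[F']=\int_0^1\E\big[DF(G^\omega)[H]\;DF'(G)[H]\big]\dd\omega .
\]
\end{enumerate}

\section{Analysis of Words in Matrix and Entry-wise Products}\label{sec:words}

\subsection{Regular Matrices and Reduced Words}

Let $\mathfrak S$ be the group of permutations of $I$ that preserve each $I_a$. It acts on matrices by conjugation. The norm of a differential is taken with respect to the Frobenius norms. A $C^1$, $\mathfrak S$-equivariant matrix function of $G$ is called
\begin{itemize}
\item a \textbf{regular matrix} $A$ if $\|A\|\prec1$ and $\|DA\|\prec1$;
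\item a \textbf{multiplier} $\Phi$ if $\max_{ij}|\Phi_{ij}|\prec1$ and $\|D\Phi\|\prec N^{1/2}$.
\end{itemize}
Regular matrices are closed under sums, products and transposition, and they include $G_k$, $p_a$ and $J_{ab}$. Multipliers are closed under sums, Hadamard products and transposition. If a regular matrix or a multiplier is evaluated at $G^\omega$, it remains one as a function of $(G,G')$, uniformly in $\omega$.

\begin{lem}[Variation Lemma]\label{lem:var}
Let $F$ be a scalar or matrix-valued multilinear function of finitely many regular matrices and multipliers. Form $F'$ by replacing one argument with an independent matrix of i.i.d.\ centered Gaussian entries, of variance $1/N$ for a regular matrix and of variance $1$ for a multiplier. Suppose that $\sigma(F')\prec\delta$ for each choice of argument, where $\sigma$ is computed given $G$. Then $F-\E F\prec\delta$.
\end{lem}

\begin{proof}
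By the Leibniz rule, $DF[H]$ is a sum of terms in which one argument $A$ is replaced by $DA[H]$. Given $G$, the matrix $DA[H]$ is Gaussian, with covariance at most $\|DA\|^2/N$ times the identity. Since $\sigma$ is monotone in this covariance, the claim follows from \ref{T1}, \ref{T2} and H\"older's inequality.
\end{proof}

The $\mathfrak S$-invariant matrices are spanned by the $p_a$ and the $J_{ab}$. So for a regular matrix $A$, the mean $\E A$ is a combination of these with coefficients $\prec1$. Write $\bar A=\E\,\sE(A)$. For deterministic unit vectors $v,v'$, Lemma~\ref{lem:var} gives
\begin{equation}\label{eq:conc}
v^\top(A-\E A)v'\prec N^{-1/2},\qquad \sE(A)-\bar A\prec N^{-1/2},\qquad \max_{ij}|(A-\bar A)_{ij}|\prec N^{-1/2}.
\end{equation}
The same lemma gives $\Phi-\E\Phi\prec N^{1/2}$ for a multiplier. Hence
\begin{equation}\label{eq:reg}
\E\Phi_{ij}\prec N^{-1/2}\ \text{ for all }i\ne j\quad\Longrightarrow\quad N^{-1/2}\Phi\text{ is regular}.
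\end{equation}

We now consider linear operators $\cL$ on the space of matrices. Their entries $\cL(\alpha,\alpha')$ are indexed by positions $\alpha=(i,j)$ and $\alpha'=(i',j')$. We write $A\otimes B$ for $H\mapsto AHB^\top$, $\Phi$ for $H\mapsto\Phi\odot H$, and $\sT$ for $H\mapsto H^\top$. There are three building blocks.
\begin{itemize}
\item A \textbf{constant} is $d=\sum d_{ab}\,p_a\otimes p_b$ with deterministic coefficients $d_{ab}\prec1$.
\item A \textbf{tensor factor} is $A\otimes B$, where $A,B$ are regular and $\bar A=0$ or $\bar B=0$.
\item An \textbf{entry-wise factor} is a multiplier $\Phi$ with $\E\Phi_{ij}=0$ for all $i\ne j$.
\end{itemize}
A \textbf{reduced word} is $\mathcal W$ or $\mathcal W\sT$, where $\mathcal W$ is a constant or an alternating product of tensor factors and entry-wise factors. We ignore $\sT$ when we count factors, or say that a word begins or ends with a given factor. Every reduced word has norm $\prec1$.

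For regular $A$ and $B$, we have
\[
A\otimes B=\bar A\otimes\bar B+(A-\bar A)\otimes B+\bar A\otimes(B-\bar B),
\]
which is a constant plus two tensor factors. Likewise, a multiplier is a constant plus an entry-wise factor. Constants can be absorbed into a neighbouring factor, and conjugation by $\sT$ preserves each of the three classes. Therefore any product of these operators is a sum of boundedly many reduced words.

\begin{lem}\label{lem:merge}
Let $\cL_1,\cL_2$ be reduced words, neither of which begins with a tensor factor. Then $\cL_1\cL_2^*$ is a sum of terms $d$, terms $d\,\sT$, and reduced words that begin or end with an entry-wise factor. The same holds with the two kinds of factors exchanged.
\end{lem}

\begin{proof}
Move $\sT$ to the right. If the two factors at the junction are of different kinds, the product is reduced. Otherwise their product is a constant plus factors of the same kind, and only the term with the constant needs further reduction. Repeat the operation. The first factor of $\cL_1$ or the last factor of $\cL_2^*$ remains in place, unless these two are merged with each other. In that case we obtain a constant and an entry-wise factor. The exchanged statement is proved in the same way.
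\end{proof}

\subsection{Entries of a Word}

\begin{lem}\label{lem:entries}
If a reduced word $\cL$ contains a tensor factor, then $\cL(\alpha,\alpha')\prec N^{-1/2}$ for every off-diagonal position $\alpha$ and every $\alpha'$. Consequently, $\E\cL(\alpha,\alpha)\prec N^{-1/2}$ for every off-diagonal $\alpha$ and every reduced word other than a constant.
\end{lem}

\begin{proof}
The second claim follows from the first, since it is clear for the words $d\,\sT$, $\Phi$ and $\Phi\sT$. We prove the first claim by induction on the number of factors. Outer entry-wise factors and $\sT$ only rescale or permute the entries of a row. So we may assume that $\cL=L_0\Phi_1L_1\cdots\Phi_nL_n$, where the $L_k$ are tensor factors. The case $n=0$ follows from \eqref{eq:conc}. Let $n\ge1$.

\emph{Step 1: fluctuations.} We apply Lemma~\ref{lem:var} to $\cL(\alpha,\alpha')$. Replacing a multiplier gives $\sum_\beta g_\beta\,\cL_1(\alpha,\beta)\cL_2(\beta,\alpha')$, where the $g_\beta$ are standard Gaussian and $\cL_1$ is a shorter word containing $L_0$. By induction, its variance is at most $\max_\beta\cL_1(\alpha,\beta)^2\|\cL_2\|^2\prec N^{-1}$. Replacing a regular matrix by a Gaussian matrix $\Gamma$ gives $\langle M,\Gamma M'\rangle$ or $\langle M,M'\Gamma^\top\rangle$, with $\|M\|_F,\|M'\|_F\prec1$. Its variance is again $\prec N^{-1}$. Thus $\cL(\alpha,\alpha')-\E\cL(\alpha,\alpha')\prec N^{-1/2}$.

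\emph{Step 2: the mean.} The rows and columns of $\E\cL$ have Euclidean norm $\prec1$. Suppose that $\alpha'$ contains an index that is not in $\alpha$. By symmetry, the value $\E\cL(\alpha,\alpha')$ then occurs at least $cN$ times in its row, so it is $\prec N^{-1/2}$. If $\alpha$ contains an index that is not in $\alpha'$, we use the column in the same way.

It remains to bound $\E(\cL\sT^\epsilon)(\alpha,\alpha)$ for $\epsilon\in\{0,1\}$. For $\alpha\in I_a\times I_b$, this equals
\[
(N_aN_b)^{-1}\,\E\Tr\big[\Phi_1L_1\cdots\Phi_n\cdot L_n\sT^\epsilon(p_a\otimes p_b)L_0\big]+\Op(N^{-1}),
\]
by symmetry and cyclicity of the trace. The last group of operators has the form $(A\otimes B)\sT^\epsilon$. So the bracket is a sum of reduced words with at most $2n$ factors. Each of them contains a tensor factor or has the form $\Phi\sT^\epsilon$. By induction, their diagonal entries at off-diagonal positions have mean $\prec N^{-1/2}$. The remaining positions are a fraction $O(1/N)$ of the total.
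\end{proof}

\subsection{Realignment of a Word}

The \textbf{realignment} of $\cL$ is the matrix $\cR(\cL)$ with entries $\cR(\cL)_{(i,i'),(j,j')}=\cL((i,j),(i',j'))$. Its norm is of order $N$ for the identity operator. Directly from the definition,
\begin{equation}\label{eq:strip}
\big\|\cR\big((A\otimes B)\cL(A'\otimes B')\big)\big\|\le\|A\|\|B\|\|A'\|\|B'\|\,\|\cR(\cL)\| .
\end{equation}

\begin{lem}\label{lem:realign}
If a reduced word $\cL$ contains an entry-wise factor, then $\|\cR(\cL)\|\prec N^{1/2}$.
\end{lem}

\begin{proof}
We use induction on the number of factors. By \eqref{eq:strip}, we may assume that $\cL$ begins and ends with an entry-wise factor. We apply Lemma~\ref{lem:var} to $\cR(\cL)$ in the first two steps, and bound the mean in the third.

\emph{Step 1: replacing a multiplier.} Let $\cL_1$ and $\cL_2$ be the parts of the word to its left and to its right. Define matrices $M_\beta=\cL_1(\cdot,\beta)$ and $M'_\beta=\cL_2(\beta,\cdot)$. For a unit vector $v$, we have $\sum_\beta|M_\beta^\top v|^2=\sum_j\|\cL_1^*(ve_j^\top)\|_F^2$, where the $e_j$ are the coordinate vectors. Therefore
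\begin{equation}\label{eq:M}
\|M_\beta\|\le\|\cL_1\|,\qquad \Big\|\sum_\beta M_\beta M_\beta^\top\Big\|+\Big\|\sum_\beta M_\beta^\top M_\beta\Big\|\le CN\|\cL_1\|^2,
\end{equation}
and similarly for $M'_\beta$. The realignment is the Kronecker sum $\sum_\beta g_\beta\,M_\beta\otimes M'_\beta$. By \eqref{eq:M}, it has $\sigma^2\le CN\|\cL_1\|^2\|\cL_2\|^2\prec N$.

\emph{Step 2: replacing a regular matrix.} Since $\mathrm{Id}\otimes\Gamma=\sT(\Gamma\otimes\mathrm{Id})\sT$, the word takes the form $\cL_1(\Gamma\otimes\mathrm{Id})\cL_2$. Here $\cL_1$ and $\cL_1\sT$ are shorter reduced words containing an entry-wise factor, and $\|\cL_2\|\prec1$. The realignment is
\[
\cR_{(i,i'),(j,j')}=\sum_{k,k',l}\cL_1(ij,kl)\,\Gamma_{kk'}\,\cL_2(k'l,i'j').
\]
Let $\|V\|_F=1$, and put $Y_{k'i'}(j,l)=\sum_{j'}\cL_2(k'l,i'j')V_{jj'}$. Then
\[
\E_\Gamma|\cR V|^2=\frac1N\sum_{k',i'}|\cR(\cL_1)Y_{k'i'}|^2\le\frac{\|\cR(\cL_1)\|^2}N\,\|\cL_2(\mathrm{Id}\otimes V^\top)\|_F^2\le C\|\cR(\cL_1)\|^2\|\cL_2\|^2 .
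\]
For the transpose, put $Y'_{k'j'}(i,l)=\sum_{i'}V_{ii'}\cL_2(k'l,i'j')$. Since $\cL_1(ij,kl)=\cR(\cL_1\sT)_{(i,l),(j,k)}$, we get
\[
\E_\Gamma|\cR^\top V|^2=\frac1N\sum_{k',j'}|\cR(\cL_1\sT)^\top Y'_{k'j'}|^2\le C\|\cR(\cL_1\sT)\|^2\|\cL_2\|^2 .
\]
By induction, both bounds are $\prec N$. Hence $\cR(\cL)-\E\cR(\cL)\prec N^{1/2}$.

\emph{Step 3: the mean.} The matrix $\cR(\E\cL)$ commutes with the action of $\mathfrak S$ on $\R^{I\times I}$, and its Frobenius norm is $\|\E\cL\|_F\prec N$. For large $N$, each coordinate matrix is fixed by a transposition of each $I_a$, so no sign representation occurs in this action. Every non-trivial irreducible component therefore has dimension at least $\min_aN_a-1$. Thus, on the orthogonal complement of the invariant matrices, every singular value of $\cR(\E\cL)$ has multiplicity at least $cN$, and so is $\prec N^{1/2}$.

On the invariant matrices, we use the nearly orthonormal basis formed by the $p_a/\sqrt{N_a}$ and the $J_{ab}$. We have $\langle U,\cR(\cL)V\rangle=\Tr(\cL^*(U\otimes V))$. If $U$ or $V$ is a matrix $J_{ab}$, then $U\otimes V$ has trace norm $O(N^{1/2})$, which suffices. Otherwise the expectation is $(N_aN_b)^{-1/2}\sum_{\alpha\in I_a\times I_b}\E\cL(\alpha,\alpha)$. This is $\prec N^{1/2}$ by Lemma~\ref{lem:entries}.
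\end{proof}

\subsection{Contraction of a Word}

For a matrix $T$, define $\cC_\cL(T)=N^{-1}\cR(\cL)T$, that is,
\[
\cC_\cL(T)_{ii'}=\frac1N\sum_{j,j'}\cL(ij,i'j')\,T_{jj'} .
\]
This operation appears in Gaussian integration by parts. Indeed, if $\Gamma$ has i.i.d.\ $\mathcal N(0,1/N)$ entries, then
\begin{equation}\label{eq:C}
\E_\Gamma\big[\cL_1(\Gamma)\,T\,\cL_2(\Gamma)^\top\big]=\cC_{\cL_1\cL_2^*}(T).
\end{equation}
We always have $\|\cC_\cL(T)\|\le C\|\cL\|\|T\|$. For a constant $d$,
\begin{equation}\label{eq:Cd}
\cC_d(T)=\sum_{a,b}d_{ab}\,\frac{\Tr(p_bT)}N\,p_a,\qquad \|\cC_{d\sT}(T)\|\le\frac CN\max_{a,b}|d_{ab}|\,\|T\| .
\end{equation}
We say that \textbf{sign symmetry} holds if, when $G$ is conjugated by any diagonal matrix of signs, all the regular matrices involved are conjugated in the same way and all the multipliers are unchanged.

\begin{prop}\label{prop:contract}
Let $T$ be regular and let $\cL$ be a reduced word. If $\cL$ begins with an entry-wise factor, then $\Pi\,\cC_\cL(T)\prec N^{-1/2}$. If it ends with one, then $\cC_\cL(T)\,\Pi\prec N^{-1/2}$. Under sign symmetry, $\Pi$ can be omitted.
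\end{prop}

\begin{proof}
We have $\cC_{(A\otimes B)\cL}(T)=A\,\cC_\cL(B^\top T)$ and $\cC_{\cL(A\otimes B)}(T)=\cC_\cL(TB^\top)A$. So we may assume that $\cL$ both begins and ends with an entry-wise factor. We apply Lemma~\ref{lem:var} to $\cC=\cC_\cL(T)$.

Replacing $T$ gives $\sigma\le C\|\cR(\cL)\|/N\prec N^{-1/2}$, by Lemma~\ref{lem:realign}. Replacing a multiplier gives $N^{-1}\sum_\beta g_\beta M_\beta TM_\beta'^{\top}$, which has $\sigma\prec N^{-1/2}$ by \eqref{eq:M}. Replacing a regular matrix in the word gives
\[
\cC_{ii'}=\frac1N\sum_{k,k',l,j}\cL_1(ij,kl)\,\Gamma_{kk'}\,\cL_2(k'l,i'j),
\]
where $T$ and the other half of the tensor factor have been absorbed into $\cL_2$. Both $\cL_1$ and $\cL_2$ contain an entry-wise factor. By Lemma~\ref{lem:realign} and \eqref{eq:strip}, both realignments are $\prec N^{1/2}$. For a unit vector $v$, put $Y_{k'}(j,l)=\sum_{i'}\cL_2(k'l,i'j)v_{i'}$. Then
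\[
\E_\Gamma|\cC v|^2=N^{-3}\sum_{k'}|\cR(\cL_1)Y_{k'}|^2\le CN^{-2}\|\cR(\cL_1)\|^2\|\cL_2\|^2\prec N^{-1}.
\]
In the same way, $\E_\Gamma|\cC^\top v|^2\le CN^{-2}\|\cR(\cL_2)\|^2\|\cL_1\|^2\prec N^{-1}$. Hence $\cC-\E\cC\prec N^{-1/2}$.

By invariance, $\E\cC=\Delta+\sum b_{ab}J_{ab}$ with $\Delta\in\cD$. Moreover,
\[
\|\Delta\Pi\|_F\le\E\|\cC\|_F\le N^{-1}\,\E\big[\|\cR(\cL)\|\,\|T\|_F\big]\prec1,
\]
so $\Delta\prec N^{-1/2}$. The terms $J_{ab}$ are annihilated by $\Pi$ on either side. Under sign symmetry, $\E\cC$ is diagonal and these terms are absent.
\end{proof}

\section{Analysis of Programs}\label{sec:prog}

From now on, $G$ includes the matrices from which $\tilde S$ is built. We write $D_k$ for the differential with respect to $G_k$. An operator is \textbf{negligible} if its norm is $\prec N^{-1/2}$. We prove the following properties of the generators by induction along the program.
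\begin{enumerate}[leftmargin=1.3cm,label={(\bfseries I\arabic*)}]
\item\label{I1} Each $S_u$ is regular, and $\bar S_u\prec N^{-1/2}$.
\item\label{I2} For a non-linear step, $D_kS_u$ is a negligible operator plus a sum of reduced words that begin with an entry-wise factor. In an odd program, sign symmetry holds for $S_u$ and for these words.
\item\label{I3} If $U,V$ are generators or transposed generators on the same block, then $N\,\E[U_{ij}V_{ij}]=\kappa(U,V)+\Op(N^{-1/2})$ at off-diagonal positions of that block.
\end{enumerate}
These properties hold for the inputs, whose partial differentials are constants. In the next two lemmas we assume them for all steps before $t$, and polynomials involve only those steps.

\subsection{The Schwinger--Dyson Equation}

\begin{lem}\label{lem:SD}
Let $U,V$ be among the $\hat S_u$ and their transposes, and let $y,y'$ be the corresponding elements of $s$. Let $T$ be regular, and sign symmetric if the program is odd. Then
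\begin{equation}\label{eq:SD}
\int_0^1\E_H\big[DU(G^\omega)[H]\;T\;DV(G)[H]^\top\big]\dd\omega=\sE(y\,\bar T\,y'^*)+\Op(N^{-1/2}).
\end{equation}
The same holds with $G$ and $G^\omega$ exchanged. Moreover, parts \textup{(ii)} and \textup{(iii)} of Theorem~\ref{thm:main} hold.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $U_0,V_0$ be the corresponding matrices before the modification \eqref{eq:hat}. Put $\cL^\omega=\sum_kD_kU_0(G^\omega)\,D_kV_0(G)^*$. By \ref{I2} and Lemma~\ref{lem:merge}, up to a negligible operator, $\cL^\omega$ is the sum of a constant $d^\omega$, a term $d'\sT$, and reduced words that begin or end with an entry-wise factor.

Let $\alpha$ be an off-diagonal position in $I_a\times I_b$. By \ref{T3},
\[
N\operatorname{Cov}\big((U_0)_\alpha,(V_0)_\alpha\big)=\int_0^1\E\cL^\omega(\alpha,\alpha)\,\dd\omega .
\]
By Lemma~\ref{lem:entries} and \ref{I3}, up to $\Op(N^{-1/2})$, the integral $\int d^\omega_{ab}\,\dd\omega$ equals $\kappa(y,y')$ if both matrices are on the block $(a,b)$, and zero otherwise. Together with \eqref{eq:Cd} and \eqref{eq:conc}, this gives
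\[
\int_0^1\cC_{d^\omega}(T)\,\dd\omega=\sE(y\bar Ty'^*)+\Op(N^{-1/2}).
\]

\emph{Step 2.} If the program is odd, or if $U$ and $V$ are both inputs, then \eqref{eq:SD} follows from \eqref{eq:C}, \eqref{eq:Cd} and Proposition~\ref{prop:contract}. Otherwise there are two cases.

Suppose that $U$ is an input and $V$ is not. The integrand is $\cC_{\cL^\omega}(T\Pi)\,\Pi$, since $U$ does not depend on $\tilde S$. All the words end with an entry-wise factor, so the integrand is $\prec N^{-1/2}$. The main term in \eqref{eq:SD} vanishes because $\kappa(y,y')=0$. The case where only $V$ is an input is symmetric.

Suppose that neither is an input. The two parts of \eqref{eq:hat} depend on different components of $G$, so their contributions add. By Proposition~\ref{prop:contract}, the first part contributes
\[
\int_0^1\Pi\,\cC_{\cL^\omega}(\Pi T\Pi)\,\Pi\,\dd\omega=\Pi\,\sE(y\bar Ty'^*)+\Op(N^{-1/2}).
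\]
For the second part, write $\tilde S-\Pi\tilde S\Pi=\Pi^\perp\tilde S+\Pi\tilde S\Pi^\perp$, where $\Pi^\perp=\mathrm{Id}-\Pi$ has rank $r$. By \eqref{eq:Cd}, it contributes $\Pi^\perp\sE(y\bar Ty'^*)+\Op(N^{-1/2})$. This proves \eqref{eq:SD}. The proof is the same with $G$ and $G^\omega$ exchanged.

\emph{Step 3.} We have $\E U\prec N^{-1/2}$. For non-linear steps this follows from \ref{I1}, because the terms $J_{ab}$ in the mean are removed by $\Pi$ or by sign symmetry. Let $Q$ be a monomial without $J$. Applying \ref{T3} and \eqref{eq:SD} to $\E[U\,Q(\hat S)]$ yields the recursion \eqref{eq:rec}, with an error $\Op(N^{-1/2})$ in operator norm. By induction on the degree, $\E Q(\hat S)=\sE(Q)+\Op(N^{-1/2})$. Part (ii) then follows from \eqref{eq:conc}. Changing $S$ into $\hat S$, or setting $J=0$, changes a polynomial by a matrix of bounded rank and of norm $\prec1$. This gives (iii).
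\end{proof}

\subsection{The Law of the Entries}

\begin{lem}\label{lem:CLT}
Let $W\in\cG$. Up to a negligible operator, $D_kW$ is a sum of reduced words that do not begin with an entry-wise factor. Moreover, let $W_1,\dots,W_n\in p_a\cG p_b$, let $\alpha$ be an off-diagonal position in $I_a\times I_b$, and put $\xi^N=(\sqrt N(W_k)_\alpha)_{k\le n}$. Then $\xi^N\prec1$, and for every smooth $\varphi$,
\[
\E\varphi(\xi^N)=\E\varphi\big(\xi(W_1),\dots,\xi(W_n)\big)+\Op(N^{-1/2}).
\]
\end{lem}

\begin{proof}
The first claim is clear for inputs. For a monomial $Q=y_1\cdots y_n$, write $Q_{<l}=y_1\cdots y_{l-1}$ and $Q_{>l}=y_{l+1}\cdots y_n$. Definition \eqref{eq:lw} gives
\[
D_k\,w(Q)=\sum_l\big[Q_{<l}\otimes Q_{>l}^\top-\sE(Q_{<l})\otimes\sE(Q_{>l})\big]\,D_ky_l .
\]
By Theorem~\ref{thm:main}(iii), each bracket is a sum of tensor factors plus a negligible operator. By \ref{I2}, the words in $D_ky_l$ do not begin with a tensor factor. The products are therefore reduced and begin with a tensor factor, which proves the first claim.

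Each $W_k$ is regular with $\bar W_k\prec N^{-1/2}$. Hence $\xi^N\prec1$ by \eqref{eq:conc}, and $\E\xi^N\prec N^{-1/2}$. By \ref{T3}, for smooth $\phi$,
\[
\operatorname{Cov}\big(\xi^N_k,\phi(\xi^N)\big)=\sum_l\E\big[K_{kl}\,\partial_l\phi(\xi^N)\big],\qquad K_{kl}=\int_0^1\sum_h\big(D_hW_k(G^\omega)\,D_hW_l(G)^*\big)(\alpha,\alpha)\,\dd\omega .
\]
Lemmas~\ref{lem:merge} and \ref{lem:entries} show that $K_{kl}$ is deterministic up to $\Op(N^{-1/2})$. Its mean is $\operatorname{Cov}(\xi^N_k,\xi^N_l)$. Averaging over the block and using Theorem~\ref{thm:main}(iii), we obtain
\[
K_{kl}=\frac{N}{N_aN_b}\,\E\Tr(W_kW_l^\top)+\Op(N^{-1/2})=\E\,\xi(W_k)\xi(W_l)+\Op(N^{-1/2}).
\]
Let $\xi^\infty=(\xi(W_k))_k$ be independent of $\xi^N$. Differentiate $\E\varphi(\sqrt v\,\xi^N+\sqrt{1-v}\,\xi^\infty)$ in $v\in(0,1)$, and integrate by parts in both variables. The derivative is $\Op(N^{-1/2}v^{-1/2})$, and integrating it concludes the proof.
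\end{proof}

\subsection{The Induction Step}

Use the notation of \eqref{eq:step}. For off-diagonal $\alpha\in I_a\times I_b$, let $\xi^N_\alpha=(\sqrt N(W_k)_\alpha)_k$. For any smooth $\phi$, the matrix with entries $\phi(\xi^N_\alpha)$ at these positions and zero elsewhere is a multiplier. In particular, $\sqrt NX_t$ is a multiplier. Its entries have mean $\prec N^{-1/2}$, by Lemma~\ref{lem:CLT} and the choice of $m_t$. So $X_t$ is regular by \eqref{eq:reg}. Since $X_t$ has zero diagonal and $\bar\Lambda_t\prec N^{-1/2}$, property \ref{I1} holds for $S_t$.

Let $\Phi_l$ be the multiplier associated with $\partial_l\varphi_t$. The chain rule gives
\[
D_kS_t=\sum_l\big(\Phi_l-\E[\partial_l\varphi_t]\,p_a\otimes p_b\big)\,D_kW_l .
\]
By Lemma~\ref{lem:CLT}, each bracket is an entry-wise factor plus a negligible constant, and the words in $D_kW_l$ do not begin with an entry-wise factor. The products are therefore reduced and begin with an entry-wise factor. In an odd program, $\varphi_t$ is odd by induction, so $m_t=0$ and $\partial_l\varphi_t$ is even. This gives sign symmetry, and \ref{I2} is proved.

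Finally, \ref{I3} follows from \eqref{eq:exact} and Lemma~\ref{lem:CLT}, applied to products of two of the functions $\psi_u$, or of a function $\psi_u$ and the entry of an input. This completes the induction. Lemma~\ref{lem:SD} now holds for the whole program.

\section{Analysis of the Outliers}\label{sec:out}

Fix a pencil $l$ as in Section~\ref{sec:reminder}, and let $L=\sa_0+\hat L$ be its value at $\hat S$. Put $\Sigma=\spec(l)$ and $\tr=N^{-1}\Tr$. Define positive $\cB$-valued measures $\mu_N$ and $\mu$ by
\[
\int\phi\,\dd\mu_N=\E\,\sE(\phi(L)),\qquad \int\phi\,\dd\mu=\sE(\phi(l)).
\]
Let $\cK(T)=\int_0^1\E_H\big[DL(G^\omega)[H]\,T\,DL(G)[H]\big]\dd\omega$, and let $\cK'$ be the same expression with $G$ and $G^\omega$ exchanged. Let $T$ be a function of $L$, possibly multiplied by an element of $\cB$, with $\|T\|+\|DT\|\prec M$. Lemma~\ref{lem:SD}, applied to the real and imaginary parts of the blocks of $T/M$, gives
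\begin{equation}\label{eq:K}
\cK(T)=\eta(\E\,\sE T)+\Op(MN^{-1/2}),\qquad \cK'(T)=\eta(\E\,\sE T)+\Op(MN^{-1/2}).
\end{equation}
We also have $\E\hat L\prec N^{-1/2}$.

\subsection{A Rate of Convergence}

\begin{lem}\label{lem:rate}
There is $c>0$ such that $\|\int\phi\,\dd(\mu_N-\mu)\|\le CN^{-c}\big(\|\phi\|_\infty+\|\phi'\|_\infty\big)$.
\end{lem}

\begin{proof}
Let $y=N^{-1/20}$ and $z=x+\mathrm iy$ with $|x|\le1/y$. Put $R=(z-L)^{-1}$ and $\sg_N=\E\,\sE R$. Since $DR[H]=R\,DL[H]\,R$, formula \ref{T3} gives $\E[\hat LR]=\E\hat L\,\E R+\E[\cK(R)R]$. By \eqref{eq:K} with $M=y^{-2}$,
\[
(z-\sa_0-\eta(\sg_N))\,\sg_N=1+\delta,\qquad \delta\prec N^{-1/2}y^{-3}.
\]
Hence $\|\sg_N^{-1}\|\le C/y$, and $\sg_N$ solves the equation of \ref{F1} at $\zeta=z-\delta\sg_N^{-1}$. We have $\zeta-z\prec N^{-3/10}$, so $\operatorname{Im}\zeta\ge y/2$ for large $N$. By uniqueness, $\sg_N=\sg(\zeta)$, and therefore
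\[
\|\sg_N-\sg(z)\|\le2y^{-2}\|\zeta-z\|\prec N^{-1/5}.
\]
Convolving $\phi$ with the Poisson kernel at height $y$ changes it by $O(y\log(1/y))$ uniformly. The integral of the convolved function against $\mu_N-\mu$ is $-\frac1\pi\int\phi(x)\operatorname{Im}(\sg_N-\sg)(x+\mathrm iy)\,\dd x$. The range $|x|\le1/y$ contributes $\Op(N^{-3/20})$. The remaining range contributes $\Op(y^2)$, because $\|L\|\prec1$.
\end{proof}

\subsection{A Self-Improving Inequality}

For a compact set $K$, let $n(K)$ be the expected number of eigenvalues of $L$ in $K$, divided by $N$.

\begin{lem}\label{lem:improve}
There is $c>0$ with the following property. If $K,K'\subset\R\setminus\Sigma$ are compact and $K$ lies in the interior of $K'$, then for every $A>0$,
\[
n(K)\le CN^{-c}\,n(K')+C_AN^{-A}.
\]
\end{lem}

\begin{proof}
Write $\mathcal E$ for any quantity bounded by the right-hand side. Let $h$ be a smooth function supported in the interior of $K'$. Let $0\le\chi\le1$ be smooth, supported in $K'$, and equal to one near the support of $h$. Put $h^{[1]}(x,y)=(h(x)-h(y))/(x-y)$.

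\emph{Step 1: integration by parts.} Since $(1-\chi(x))(1-\chi(y))h^{[1]}(x,y)=0$, we have
\[
h^{[1]}(x,y)=\chi(x)\,h^{[1]}(x,y)+\big[(1-\chi(x))h^{[1]}(x,y)\big]\chi(y).
\]
The functions $h^{[1]}$ and $(1-\chi(x))h^{[1]}$ belong to all Sobolev spaces $H^q(\R^2)$. By Fourier inversion, $h^{[1]}$ is therefore an integral of products $\phi_1(x)\phi_2(y)$ of the two forms
\[
\chi(x)e^{\mathrm ivx}\cdot e^{\mathrm iv'y}\qquad\text{and}\qquad e^{\mathrm ivx}\cdot\chi(y)e^{\mathrm iv'y},
\]
against a complex measure that integrates $1+|v|+|v'|$. The differential of $h(L)$ is the corresponding integral of $\phi_1(L)\,DL[H]\,\phi_2(L)$. Thus, for $\bb\in\cB$, formula \ref{T3} gives
\[
\E\tr[\bb\hat L\,h(L)]=\int\E\tr\big[\bb\,\cK(\phi_1(L))\,\phi_2(L)\big]+\mathcal E .
\]
When $\phi_2$ contains $\chi$, we apply \eqref{eq:K} to $T=e^{\mathrm ivL}$, with $M=1+|v|$. The error is bounded by its operator norm times $\tr\chi(L)$, so it contributes $\mathcal E$. When $\phi_1$ contains $\chi$, we first write
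\[
\tr\big[\bb\,\cK(\phi_1(L))\,\phi_2(L)\big]=\tr\big[\phi_1(L)\,\cK'(\phi_2(L)\bb)\big].
\]
We then argue in the same way, and use the symmetry of $\eta$ with respect to the trace. Since $\bb$ is arbitrary, we obtain
\begin{equation}\label{eq:meas}
\int h(x)(x-\sa_0)\,\dd\mu_N(x)=\iint h^{[1]}(x,y)\,\eta(\dd\mu_N(x))\,\dd\mu_N(y)+\mathcal E .
\end{equation}

\emph{Step 2: linearization.} We have the identity
\[
h^{[1]}(x,y)=h(x)\frac{1-\chi(y)}{x-y}+h(y)\frac{1-\chi(x)}{y-x}+\frac{h(x)\chi(y)-h(y)\chi(x)}{x-y}.
\]
The last term is bounded and supported in $K'\times K'$. It contributes $O(n(K')^2)$ to \eqref{eq:meas}. This is $\mathcal E$, because $n(K')\le CN^{-c}$ by Lemma~\ref{lem:rate}. The same lemma gives, uniformly for $x$ in the support of $h$,
\[
\int\frac{1-\chi(y)}{x-y}\,\dd\mu_N(y)=\sg(x)+O(N^{-c}).
\]
So \eqref{eq:meas} becomes
\begin{equation}\label{eq:lin}
\int h(x)\,\mathcal S_x(\dd\mu_N(x))=\mathcal E,\qquad\text{where}\quad \mathcal S_x(\bb)=\big(x-\sa_0-\eta(\sg(x))\big)\bb-\eta(\bb)\,\sg(x).
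\end{equation}

\emph{Step 3: inversion.} Let $x\notin\Sigma$. Differentiating the equation of \ref{F1} at $\zeta=x$ in the direction $\bb$ gives
\[
\mathcal S_x\big(D\sg(x)[\bb]\big)=-\bb\,\sg(x).
\]
The same equation shows that $\sg(x)$ is invertible. So $\mathcal S_x$ is onto, hence invertible, and its inverse is smooth in $x$. Choose $h_0\ge0$ smooth, equal to one on $K$, and supported in the interior of $K'$. Apply \eqref{eq:lin} with $h$ equal to each matrix entry of $h_0(x)\mathcal S_x^{-1}$. Combining the results gives $\int h_0\,\dd\mu_N=\mathcal E$, which proves the lemma.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (ii) and (iii) were proved in Section~\ref{sec:prog}. We prove (i).

\emph{Step 1: polynomials without $J$.} Let $K\subset\R\setminus\Sigma$ be compact. Iterate Lemma~\ref{lem:improve} a finite number of times along nested neighbourhoods of $K$. This gives $n(K)\le C_AN^{-A}$ for every $A$.

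To exclude large eigenvalues, apply this bound to $L/R$ and $K=\{1\le|x|\le2\}$, for $R\ge2\|l\|+1$. The constants are uniform in $R$, because the pencils $l/R$ lie in a compact family with spectrum in $[-\frac12,\frac12]$. Take a union bound over dyadic $R\le N$, and use $\|L\|\prec1$. By the Borel--Cantelli lemma, the hypothesis of \ref{F2} holds, and so $\limsup\|Q(\hat S)\|\le\|Q(s)\|$. The reverse inequality follows from (iii) and the faithfulness of $\tau$.

\emph{Step 2: polynomials with $J$.} We use the familiar description of finite-rank letters, as in \cite{CHS}. Fix an outcome for which the limits in Step 1, in (iii), and in (ii) for the vectors $u_a$ hold for all polynomials. Fix a free ultrafilter, and let the matrices act on the ultraproduct of the spaces $\R^I$. The norm of an operator there is the ultralimit of the norms.

Let $\mathcal V$ be the closed span of the vectors $Q'(\hat S)u_a$, where $Q'$ has no letter $J$. It is invariant under all the letters and their transposes. By (ii), the action on $\mathcal V$ is determined by $s$ up to unitary equivalence. On $\mathcal V^\perp$ the $J_{ab}$ vanish, so $Q$ has norm at most $\|Q(s)\|$ there, by Step 1. The full norm is at least $\|Q(s)\|$, by (iii). It therefore equals
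\[
\max\big(\|Q(s)\|,\ \|Q|_{\mathcal V}\|\big).
\]
This depends only on $s$, and not on the outcome or the ultrafilter.

The family $\tilde S$ consists of linear combinations of the inputs of a program with no non-linear step. So everything above applies to it as well, with the same $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prog}]
Substitute $X_t=\Lambda_t+S_t$. In the odd case $S=\hat S$, and Theorem~\ref{thm:main} applies directly. In the centered case, note that for every polynomial $P$,
\[
\Pi\,w(P)\,\Pi=\Pi P\Pi-\sE(P)\Pi-\Pi\,\ell(P)\,\Pi .
\]
By induction on $t$, the matrix $\Pi X_t\Pi$ is then a polynomial in which non-linear generators enter only through $\Pi S_u\Pi=\Pi\hat S_u\Pi$. So Theorem~\ref{thm:main} applies again. Finally, if $Q$ is symmetric, the limits of $\|\phi(Q)\|$ over all real polynomials $\phi$ determine the Hausdorff limit of its spectrum.
\end{proof}

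\section{Analysis of the Spiked Model}\label{sec:spike}

\begin{proof}[Proof of Proposition~\ref{prop:rank1}]
We follow the Taylor expansion of \cite{GKKMZ}. Put $\varepsilon=\gamma/\sqrt N=\gamma_0N^{-1/(2\ks)}$. Let $D_x$ be the diagonal matrix with entries $x_i$, so that $\|D_x\|\prec1$. Let $\Phi_k$ have entries $f^{(k)}(Z_{ij})$ off the diagonal and zero on it. Then
\[
Y-Y^0=\sum_{k=1}^{\ks}\frac{\varepsilon^k}{k!\sqrt N}\,D_x^k\,\Phi_k\,D_x^k+R,\qquad \|R\|_F\prec N^{1/2}|\varepsilon|^{\ks+1}\prec N^{-1/(2\ks)} .
\]
Each $\Phi_k$ is a multiplier. By \eqref{eq:exact} and Lemma~\ref{lem:CLT}, its off-diagonal entries have mean $\vartheta_k+\Op(N^{-1/2})$. By \eqref{eq:reg}, we get $\Phi_k=\vartheta_kNJ_{11}+\Op(N^{1/2})$. The errors contribute $\Op(N^{-1/(2\ks)})$. Only the main term with $k=\ks$ is non-zero, and it is the stated spike.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BBP}]
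The construction of Section~\ref{sec:equiv} gives $Y^0=\vartheta_1(P-\sE(P))+S$. The Gaussian counterpart of $S$ is a GOE matrix of variance $\sigma^2$, independent of $P$. Put $M=\vartheta_1(P-\sE(P))+\hat S$, so that $\Pi Y^0\Pi=\Pi M\Pi$. By Theorem~\ref{thm:main}, the spectral measure of $M$ on $I_1$ converges to $\nu$, and its largest eigenvalue converges to $b$.

Condition on $x$, and let $v=\Pi x^{\ks}/\|\Pi x^{\ks}\|$. By Proposition~\ref{prop:rank1} and the law of large numbers, $\|\Pi Y\Pi-\Pi M\Pi-\theta vv^\top\|\to0$ almost surely.

Let $R(z)=(z-M)^{-1}$ for $z>b$. By polynomial approximation and Theorem~\ref{thm:main}(ii), both $v^\top R(z)v$ and $u_1^\top R(z)u_1$ converge to $G_\nu(z)$, while $u_1^\top R(z)v\to0$. On $u_1^\perp$, the resolvent of $\Pi M\Pi$ is
\[
R-\frac{R\,u_1u_1^\top R}{u_1^\top R\,u_1}.
\]
Its quadratic form $G_N(z)$ at $v$ therefore converges to $G_\nu(z)$, locally uniformly in $z>b$ and together with its derivative.

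We conclude as in \cite{BGN}. An eigenvalue $z>b+o(1)$ of $\Pi M\Pi+\theta vv^\top$ is a root of $\theta G_N(z)=1$, and its eigenvector has squared overlap $-1/(\theta^2G_N'(z))$ with $v$. Since $G_\nu$ decreases from $G_\nu(b^+)$ to $0$, the limiting equation has a root if and only if $\theta G_\nu(b^+)>1$, and that root is simple. If there is no root, $\lambda_1\to b$ by interlacing. A perturbation of vanishing norm changes neither conclusion.

If $f$ is odd, the program is odd and $Y^0=M$. The same argument then applies without $\Pi$.
\end{proof}

\end{document}
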